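\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\allowdisplaybreaks

\title{\textbf{Any $k$ Hyperplanes Miss an $\exp(-k^2/n^{1-o(1)})$ Fraction
of the Edges of the Hypercube}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The obvious way to slice many edges of the $n$-dimensional hypercube with $k$
hyperplanes is to place them between its middle layers. At most a
$2\exp(-k^2/2n)$ fraction of the edges then survives. We show that no
arrangement does substantially better. For $\sqrt n\le k\le n^{1-o(1)}$, any
$k$ hyperplanes with arbitrary real coefficients miss at least an
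$\exp(-k^2/n^{1-o(1)})$ fraction of the edges. This determines, up to a factor
$n^{o(1)}$, how many threshold gates are needed to approximate parity to a given
error. The proof builds on the Bernoulli sampling and multi-scale
Littlewood--Offord estimates used to analyze sampled fictitious play.
\end{abstract}

\section{Introduction}

A hyperplane slices an edge of the hypercube $\{-1,1\}^n$ if it strictly
separates the two endpoints. How many edges can $k$ hyperplanes slice? O'Neil
\cite{ONeil} answered this for $k=1$, and his theorem implies that the largest
possible fraction is of order $k/\sqrt n$ when $k\le\sqrt n$. For general $k$,
the question was studied by Emamy-Khansary and Ziegler \cite{EZ} and recently by
Soiffer et al.\ \cite{Soiffer}, who give bounds in small dimensions. Once $k$ is
much larger than $\sqrt n$, almost all edges can be sliced, and the problem is
to find out how many must survive.

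Asymptotic work has concentrated on whether any edge survives at all (see
\cite{Saks} for the early history). The number of hyperplanes needed to slice
every edge is at most $\lceil 4n/5\rceil$ \cite{Soiffer} and is conjectured to
be linear in $n$. The exponent in the lower bound was raised from $1/2$ to
$0.51$ by Yehuda and Yehudayoff \cite{YY}, to $2/3$ by Klein \cite{Klein}, and
to $13/19$ by Sauermann and Xu \cite{SX}. A very recent preprint \cite{Recent}
announces $n^{1-o(1)}$.

These statements say little about the number of surviving edges. If $k$
hyperplanes cannot slice all edges in dimension $d$, then they miss an edge in
each of $2^{n-d}$ parallel subcubes. For $k=n^\alpha$ with $1/2<\alpha<1$, this
guarantees a surviving fraction of $\exp(-n^{\alpha+o(1)})$, and even the
conjectured linear bound would give no better exponent. Parallel hyperplanes, on
the other hand, leave a fraction $\exp(-n^{2\alpha-1+o(1)})$. As far as we know,
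the correct exponent has not been determined for any such $\alpha$.

This note shows that it is $2\alpha-1$. Our starting point is the analysis of
sampled fictitious play by Li and Tewari \cite{LT}. They bound the probability
that one round changes the best response to a Bernoulli sample of the history,
by applying Littlewood--Offord theory at each scale of payoffs. With two
strategies, such a change corresponds to an edge sliced by a hyperplane. We use
this kind of estimate on a nested sequence of Bernoulli samples of the
coordinates, and slightly bias the remaining signs between samples.

\section{Preliminaries}

The hyperplanes are the zero sets of $\ell_i(x)=\langle a_i,x\rangle-b_i$ for
$i\in[k]$, where $a_i\in\R^n$ and $b_i\in\R$. Hyperplane $i$ slices the edge
$\{x,y\}$ if $\ell_i(x)\ell_i(y)<0$. An edge is \emph{missed} if no hyperplane
slices it. Let $\mu(n,k)$ be the smallest possible fraction of missed edges
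among all $n2^{n-1}$ edges.

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of
a matrix, and $\|\cdot\|_F$ for the Frobenius norm. The restriction of $a_i$ to
a set $J$ of coordinates is $a_{i,J}$, and $V_J$ consists of the columns of a
matrix $V$ indexed by $J$. Logarithms are natural. The notation $A\lesssim B$
hides an absolute constant, and $n$ is always assumed to be sufficiently large.
We fix
\[
L=\log n,\qquad q=1/\bigl\lceil \exp\sqrt{L\log L}\,\bigr\rceil,\qquad
\Lambda=L^8 .
\]
Thus $1/q$ is an integer that exceeds every fixed power of $L$, and
$1/q=n^{o(1)}$.

For $z\in[-1,1]^n$, let $P_z$ be the product distribution on $\{-1,1\}^n$ with
mean $z$. To \emph{round} a set of coordinates of $z$ is to replace each of
them, independently, by a random sign with the same mean.

Besides standard inequalities, convex duality and the theorem of Erd\H{o}s
stated below, we use the matrix Chernoff bound \cite[Theorem 5.1.1]{Tropp}. It
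says that independent positive semidefinite $d\times d$ random matrices with
$\|X_j\|\le R$ satisfy
\begin{equation}\label{eq:tropp}
\E\Bigl\|\sum_j X_j\Bigr\|\le(e-1)\Bigl\|\sum_j\E X_j\Bigr\|+R\log d .
\end{equation}

\section{Result and Discussion}

Put $\omega=\exp\bigl(110\sqrt{\log n\log\log n}\bigr)=n^{o(1)}$.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$ and all $\sqrt n\le k\le n/\omega$,
\[
\exp(-\omega k^2/n)\le\mu(n,k)\le2\exp(-k^2/2n).
\]
In particular, $\log(1/\mu(n,\lfloor n^\alpha\rfloor))=n^{2\alpha-1+o(1)}$ for
every fixed $\alpha\in(1/2,1)$.
\end{theorem}

The lower bound is the new statement. We first discuss its tightness, its
consequences and its limits.

\paragraph{Parallel hyperplanes}
Take the hyperplanes $\sum_jx_j=t$ for the integers $t\equiv n-1\pmod 2$ with
$|t|\le k-1$. There are at most $k$ of them. The coordinate sum of the midpoint
of a uniformly random edge is a sum of $n-1$ independent fair signs. The edge is
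missed only if this sum has absolute value at least $k$, so Hoeffding's
inequality gives the upper bound in Theorem~\ref{thm:main}.

\paragraph{Approximating parity}
Let $f$ be any function of $k$ linear threshold gates with real weights, where
$k$ is in the range of the theorem. Shift the thresholds slightly so that no
vertex lies on a hyperplane. Then $f$ is constant on each missed edge, so it
disagrees with parity at one endpoint. Each vertex lies on $n$ edges, and
therefore
\[
P_0\bigl(f(x)\ne\mathrm{parity}(x)\bigr)\ge\tfrac12\exp(-\omega k^2/n).
\]
The parallel hyperplanes above, combined by one more threshold gate, have error
at most $2\exp(-k^2/2n)$. So error $\delta$ requires
$\sqrt{n\log(1/\delta)}/n^{o(1)}$ gates, and this is tight. The case of constant
error is well known \cite{KW,CSS}. For polynomially bounded integer weights, a
bound of this form can be obtained from rational approximation \cite{BRS} and
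the counting argument of \cite{ABFR}. Our bound places no restriction on the
weights.

\paragraph{Slicing every edge}
Taking $k=\lfloor n/\omega\rfloor$ shows that $n^{1-o(1)}$ hyperplanes are
needed to slice all edges. This is the bound announced in \cite{Recent}, and we
claim no priority for it. Our proof does not use that paper.

\paragraph{What is not proved}
The theorem determines $\log(1/\mu(n,k))$ only up to a factor of order $\omega$.
It does not settle the conjecture that slicing all edges takes $\Omega(n)$
hyperplanes.

\paragraph{Origins of the method}
Bernoulli sampling, and the use of Erd\H{o}s's theorem at each scale after
conditioning on the other signs, follow \cite{LT}. The random partition in
Lemma~\ref{lem:sample} is Peres's device \cite{Peres}. Looking for a missed edge
under a biased product distribution, after discarding a few troublesome
coordinates, is the strategy of \cite{YY,Klein,SX}. Lemma~\ref{lem:push} is a
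smooth relative of Bang's lemma \cite{Bang,Ball}, which \cite{YY} brought to
this problem. Lemma~\ref{lem:scale} uses a convex program of Eisenberg--Gale
type \cite{EG}. What we add is a way to alternate these tools so that the total
bias has squared norm only $k^2/n^{1-o(1)}$.

\section{Proof of the Main Result}

The argument has three steps. The first turns the counting problem into a search
for a good fractional point. The second, which contains most of the work, shows
how to reduce the number of hyperplanes near that point. The third iterates the
reduction. Proofs of the statements in the first two steps are collected in
Appendix~\ref{app}.

\subsection{Step 1: From Counting Edges to Fractional Points}

Fix the hyperplanes, with $k\le n$. Define
\[
U(z)=P_z(x\text{ is an endpoint of a missed edge}),\qquad H(z)=-\log U(z).
\]
The fraction of missed edges is at least $U(0)/n$, so we need an upper bound on
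$H(0)$. We will change $z$ in two ways, whose costs are as follows.

\begin{lemma}\label{lem:cost}
(i) Let $w$ be obtained from $z$ by rounding a possibly random set of
coordinates, chosen before the signs are drawn. Every event of probability at
least $1/2$ contains an outcome with $H(z)\le H(w)+1$.

(ii) Suppose $w,w+p\in[-1,1]^n$, and $|w_j|\le1/2$ whenever $p_j\ne0$. Then
$H(w)\le2H(w+p)+2\|p\|^2$.
\end{lemma}

A \emph{position} consists of a point $z$, a set $J$ of \emph{free} coordinates,
and a set $N\subseteq[k]$ of \emph{close} hyperplanes. We require $z_j=\pm1$
outside $J$ and $|z_j|\le1/2$ on $J$. Hyperplanes with $a_{i,J}=0$ are ignored,
since they slice no edge in a free direction. Every other hyperplane outside $N$
is called \emph{distant} and must satisfy $\ell_i(z)\ne0$. Let $V$ be the matrix
with rows $a_{i,J}/|\ell_i(z)|$ for distant $i$. The position has
\emph{parameters} $(\nu,m,\tau)$, three positive numbers, if
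\[
|N|\le m,\qquad\|V\|_F^2\le m,\qquad
\|V_{J^*}\|^2\le\tau\ \text{ for some }J^*\subseteq J\text{ with }|J^*|\ge\nu .
\]
Our goal is to make $m$ small before the free coordinates run out.

\begin{lemma}\label{lem:end}
If a position has parameters $(\nu,m,\tau)$ with $m\le1/20$, then $H(z)\le1$.
\end{lemma}

\subsection{Step 2: Thinning the Close Hyperplanes by Sampling}

We will keep a Bernoulli sample of the free coordinates and round the others.
The small ball theorem of Erd\H{o}s shows that the sampled coordinates are then
rarely large enough to switch the sign of a given $\ell_i$.

\begin{theorem}[Erd\H{o}s \cite{Erdos}]\label{thm:erdos}
Let $u_1,\dots,u_t$ be reals of absolute value at least $1$, and let
$\xi_1,\dots,\xi_t$ be independent fair signs. For every $b\in\R$ and
$\Delta\ge0$,
\[
P\Bigl(\Bigl|\sum_g\xi_gu_g-b\Bigr|\le\Delta\Bigr)
\le(\lfloor\Delta\rfloor+1)\,2^{-t}\binom{t}{\lfloor t/2\rfloor}
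\le\frac{\Delta+1}{\sqrt{t+1}} .
\]
\end{theorem}

We need a version for biased signs and blocks of coordinates.

\begin{corollary}\label{cor:blocks}
Let $x$ have independent $\pm1$ coordinates with means in $[-1/2,1/2]$. Suppose
that $a$ has Euclidean norm at least $u>0$ on each of $t\ge0$ disjoint sets of
coordinates. For every $b\in\R$ and $\Delta\ge0$,
\[
P\bigl(|\langle a,x\rangle-b|\le\Delta u\bigr)\le7(\Delta+1)/\sqrt{t+1}.
\]
\end{corollary}

Applying the corollary at the scale of each block in turn gives a switching
estimate that holds for arbitrary coefficients.

\begin{lemma}\label{lem:sample}
Let $z$ and $J$ belong to a position, and let $J^\circ\subseteq J$. Form $J_1$
by including each element of $J^\circ$ independently with probability $q$, and
obtain $w$ by rounding $J\setminus J_1$. For every $i$,
\[
\E\,\frac{\|a_{i,J_1}\|}{\|a_{i,J_1}\|+|\ell_i(w)|}\lesssim L\sqrt q ,
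\]
where $0/0$ is read as $0$.
\end{lemma}

Sampling alone can only handle about $\sqrt n$ hyperplanes. To go further, we
move the point after each sample. The next lemma assigns to each close
hyperplane a scale $\sigma_i$, which measures how far a short move can change
$\ell_i$.

\begin{lemma}\label{lem:scale}
Let $c_i,\eta_i>0$ for $i\in I_1$, with $\sum_ic_i\le M$, and let $\tau_1>0$.
For $J'\subseteq[n]$, define
\[
\Psi(J')=\max_K\ \sum_{i\in I_1}c_i
\log\bigl(\eta_i^2+a_{i,J'}^\top Ka_{i,J'}\bigr)-\tau_1\tr K,
\]
where $K$ ranges over positive semidefinite matrices indexed by $J'$ with
diagonal entries at most $1$. For an optimal $K$, put
$\sigma_i^2=\eta_i^2+a_{i,J'}^\top Ka_{i,J'}$ and $v_i=a_{i,J'}/\sigma_i$. There
are numbers $\lambda_j\ge0$, $j\in J'$, such that
\[
\sum_ic_iv_iv_i^\top\preceq\diag(\tau_1+\lambda_j),\qquad
\sum_j\lambda_j\le\sum_j(\tau_1+\lambda_j)K_{jj}\le M,
\]
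and $\Psi(J'\setminus\{j\})\le\Psi(J')-\lambda_j$ for each $j$. Moreover, every
$i$ satisfies $v_i^\top Kv_i\ge1/2$ or $\sigma_i\le\sqrt2\,\eta_i$.
\end{lemma}

The move itself maximizes a convex reward for leaving the hyperplanes, minus a
penalty for its length. The second-order condition at the maximum shows that few
hyperplanes remain nearby. In the statement, $I_0$ stands for the hyperplanes
that are already distant, and $\theta$ is the factor by which the number of
close ones should shrink.

\begin{lemma}\label{lem:push}
Let $0<\theta<1/4$, $0<M\le n\tau_1$ and $J'\subseteq[n]$. For $i$ in a finite
disjoint union $I_0\cup I_1$, let $v_i\in\R^{J'}$, $y_i\in\R$,
$c_i\in[1,1/\theta]$ and $\varepsilon_i=\theta c_i$, with $c_i=1$ on $I_0$. Let
$K\succeq0$ have diagonal entries at most $1$, and let $D_j=2\tau_1+\lambda_j$
with $\lambda_j\ge0$. Assume the following.
\begin{enumerate}
\item[(a)] $\sum_ic_iv_iv_i^\top\preceq\diag(D_j)$, $\sum_j\lambda_j\le M$ and
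$\sum_jD_jK_{jj}\le2M$.
\item[(b)] $\|v_i\|\le\varepsilon_i$ for every $i$.
\item[(c)] $\sum_{i\in I_1}c_i\le M$ and $\sum_{i\in I_0}\|v_i\|^2\le\theta M$.
\item[(d)] Every $i\in I_0$ has $|y_i|\ge1/2$. Every $i\in I_1$ has
$|y_i|+\varepsilon_i\ge1/2$ or $v_i^\top Kv_i\ge1/2$.
\end{enumerate}
Then there is $p\in\R^{J'}$ with $\|p\|_\infty\le1/L$ and $\|p\|^2\le M/\tau_1$
that has the following properties. Put $y_i'=y_i+\langle v_i,p\rangle$ and
$N'=\{i:|y_i'|\le\varepsilon_i\}$, and let $V'$ have rows $v_i/|y_i'|$ for
$i\notin N'$. Then
\[
|N'|+\|V'\|_F^2\lesssim L^4\theta M,
\]
and deleting at most $2M/\tau_1$ columns of $V'$ leaves a matrix of squared
operator norm $\lesssim L^4\tau_1/\theta$.
\end{lemma}

One sample followed by one move makes a round. There are two kinds of round. The
first is always available and keeps $m/\tau$, which governs the cost, unchanged.
The second needs $\tau$ to be small, and reduces $m$ about as fast as the number
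of free coordinates.

\begin{theorem}\label{thm:round}
Consider a position with parameters $(\nu,m,\tau)$ such that
\[
\nu\ge q^{-4},\qquad m/\tau\le q^3\nu,\qquad
|z_j|\le1/2-1/L\ \text{ for }j\in J .
\]
Let $\theta=\sqrt q$, or let $\theta=q$ and assume also that $\tau\le q^2$. Then
there is a position with point $z'$, free set $J'\subseteq J$ and parameters
\[
\bigl(q\nu/8,\ \Lambda\theta m,\ \Lambda q\tau/\theta\bigr),
\]
such that $|z_j'-z_j|\le1/L$ for $j\in J'$ and
\[
H(z)\le2H(z')+1+\frac{m}{q^2\tau}.
\]
\end{theorem}

\subsection{Step 3: From One Round to Many}

Let $\sqrt n\le k\le n/\omega$, and set
\[
B=q^{-100}k^2/n,\qquad S=\lceil4L/\log(1/q)\rceil .
\]
Since $S\le5\sqrt{L/\log L}$, we have
\begin{equation}\label{eq:S}
\Lambda^S\le q^{-40},\qquad8^S\le q^{-1},\qquad q^S\le n^{-4},\qquad S\le L/2 .
\end{equation}
The range of $k$ gives $1\le B\le q^4n$.

Start from $z=0$, $J=[n]$ and $N=[k]$. There are no distant hyperplanes, so this
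position has parameters $(n,k,k/B)$. Apply Theorem~\ref{thm:round} with
$\theta=\sqrt q$ as long as $\nu\ge8B/q^5$, and with $\theta=q$ afterwards. Stop
as soon as $m\le1/20$.

Each round multiplies $m$ by at most $\Lambda\sqrt q$. By \eqref{eq:S}, we have
$k(\Lambda\sqrt q)^S\le q^{-40}/n<1/20$, so there are at most $S$ rounds. Each
round moves a free coordinate by at most $1/L$, so the hypothesis on $z$ always
holds. We check the remaining hypotheses.

In rounds with $\theta=\sqrt q$, we have $m/\tau=B$ and $\nu\ge8B/q^5$, which is
enough. Suppose that we pass to $\theta=q$ after $s$ such rounds. At that moment
\[
B/q^4\le\nu=n(q/8)^s<8B/q^5 .
\]
Hence $q^s=8^s\nu/n\le B/(q^7n)$, and
\[
\tau=\frac kB\,\Lambda^sq^{s/2}\le\Lambda^sq^{-7/2}\frac{k}{\sqrt{Bn}}
=\Lambda^sq^{93/2}.
\]
Each later round multiplies $\tau$ by $\Lambda$, multiplies $m/\tau$ by $q$, and
multiplies $m/(\tau\nu)$ by $8$. By \eqref{eq:S}, these rounds all have
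\[
\tau\le q^{-40}q^{93/2}\le q^2,\qquad m/(\tau\nu)\le8^Sq^4\le q^3 .
\]
Because $m>1/20$, they also have $\nu\ge m/(q^3\tau)\ge q^{-4}$. So
Theorem~\ref{thm:round} applies in every round.

Throughout the process $m/\tau\le B$, and the last position has $H\le1$ by
Lemma~\ref{lem:end}. Working backwards through the rounds,
\[
H(0)\le2^S(2+B/q^2)\le q^{-104}k^2/n .
\]
The fraction of missed edges is at least
$\exp(-H(0)-L)\ge\exp(-\omega k^2/n)$. This proves Theorem~\ref{thm:main}.

\section{Conclusion}

For $k=n^\alpha$ with $1/2<\alpha<1$, we have determined the exponent of the
fraction of edges that $k$ hyperplanes must miss, and parallel hyperplanes
attain it. The factor $\omega$ comes from losing a power of $\log n$ in each
round. We do not know whether it can be replaced by a constant for $k$ up to a
small multiple of $n$, which would imply the linear slicing conjecture. Another
natural question is whether a similar bound holds for hypersurfaces of fixed
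degree.

\appendix
\section{Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
The function $U$ is multilinear, so $\E\,U(w)=U(z)$. An event of probability at
least $1/2$ therefore contains an outcome with $U(w)\le2U(z)$. This gives (i).

For (ii), the Cauchy--Schwarz inequality gives
\[
U(w+p)^2\le U(w)\,\E_{P_w}\Bigl(\frac{dP_{w+p}}{dP_w}\Bigr)^2
=U(w)\prod_{j:\,p_j\ne0}\Bigl(1+\frac{p_j^2}{1-w_j^2}\Bigr)
\le U(w)e^{2\|p\|^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:end}]
There are no close hyperplanes, and $J$ is nonempty because $\nu>0$. Let
$x\sim P_z$. By Chebyshev's inequality and a union bound, with probability at
least $1-4\|V\|_F^2\ge4/5$ every distant $i$ has
$|\ell_i(x)|>|\ell_i(z)|/2$. Flipping a coordinate $j\in J$ changes $\ell_i$ by
\[
2|a_{ij}|\le2\sqrt m\,|\ell_i(z)|<|\ell_i(z)|/2 .
\]
So the edge at $x$ in direction $j$ is missed, and $U(z)\ge4/5$.
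\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blocks}]
Generate each $x_j$ as follows. With probability $1/2$ it is a fair sign, and
otherwise it is a sign with mean $2\E x_j$. Let $Y_g$ be the sum of $a_jx_j$
over the fair coordinates in the $g$th block, and let $u_g\ge u$ be the norm of
$a$ on that block. Then $\E Y_g^2=u_g^2/2$ and $\E Y_g^4\le3u_g^4/4$. By the
Paley--Zygmund inequality,
\[
P(|Y_g|\ge u/3)\ge P(Y_g^2\ge u_g^2/8)\ge3/16 .
\]
These events are independent. The number $T$ of them that occur thus dominates a
binomial variable with parameters $t$ and $3/16$, and so
$\E(T+1)^{-1}\le16/(3(t+1))$.

Condition on the set of fair coordinates, on all terms not belonging to any
$Y_g$, on all $|Y_g|$, and on the signs of those $Y_g$ with $|Y_g|<u/3$. The
remaining $T$ signs are independent and fair. Theorem~\ref{thm:erdos} bounds the
conditional probability in question by $(3\Delta+1)/\sqrt{T+1}$. By Jensen's
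inequality, its expectation is at most
$(3\Delta+1)\sqrt{16/(3(t+1))}\le7(\Delta+1)/\sqrt{t+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $r=1/q$. We can generate $J_1$ by coloring $J^\circ$ independently and
uniformly with $r$ colors, and then choosing a uniformly random color class.
Condition on the coloring, and list the classes in decreasing order of the norm
of $a_i$ on them.

Suppose that $J_1$ is the $g$th class and that $\rho=\|a_{i,J_1}\|>0$. The first
$g-1$ classes are rounded, and $a_i$ has norm at least $\rho$ on each.
Corollary~\ref{cor:blocks} gives
$P(|\ell_i(w)|\le\Delta\rho)\le7(\Delta+1)/\sqrt g$. Hence
\[
\E\frac{\rho}{\rho+|\ell_i(w)|}
=\int_0^\infty\frac{P(|\ell_i(w)|\le\Delta\rho)}{(1+\Delta)^2}\,d\Delta
\le\frac{7\log(1+r)}{\sqrt g}+\frac1r .
\]
Averaging over $g\in[r]$ gives a bound of order
$\log(1+r)/\sqrt r\lesssim L\sqrt q$.
\end{proof}

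\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Let $f$ be the objective. It is concave, its feasible set is compact, and half
the identity matrix is strictly feasible. So there are multipliers
$\lambda_j\ge0$ with $\lambda_j(1-K_{jj})=0$ such that $K$ maximizes
\[
f(K')+\sum_j\lambda_j(1-K'_{jj})
\]
over all $K'\succeq0$. The gradient of this function at $K$ is
\[
\sum_ic_iv_iv_i^\top-\diag(\tau_1+\lambda_j).
\]
By optimality on the cone, the gradient is negative semidefinite and has zero
inner product with $K$. The first fact is the claimed matrix inequality. The
second gives
\[
\sum_j(\tau_1+\lambda_j)K_{jj}=\sum_ic_iv_i^\top Kv_i\le M,
\]
and $\sum_j\lambda_j=\sum_j\lambda_jK_{jj}$ is no larger.

Any feasible $K'$ with $K'_{jj}=0$ satisfies $f(K')+\lambda_j\le f(K)$, which
bounds $\Psi(J'\setminus\{j\})$. The last assertion follows from
$v_i^\top Kv_i=1-\eta_i^2/\sigma_i^2$.
\end{proof}

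\begin{proof}[Proof of Lemma~\ref{lem:push}]
Let $\phi_i$ be a function with $\phi_i'(t)=\arctan(t/\varepsilon_i)$, so that
$\phi_i''(t)=\varepsilon_i/(t^2+\varepsilon_i^2)$. Put
\[
R_i(u)=\phi_i(y_i+u)-\phi_i(y_i)-\phi_i'(y_i)u .
\]
Since $|\phi_i'|\le\pi/2$, we always have $R_i(u)\le\pi|u|\le13u^2+1$.

For $i\in I_0$ the additive term is unnecessary. If $|u|\ge1/4$, then
$\pi|u|\le13u^2$. If $|u|<1/4$, then $\phi_i''(t)\le1/(2|t|)\le2$ between $y_i$
and $y_i+u$, so $R_i(u)\le u^2$. By (a) and (c), it follows that
\begin{equation}\label{eq:reward}
\sum_ic_iR_i(\langle v_i,p\rangle)\le M+13\sum_jD_jp_j^2 .
\end{equation}

Let $h=\lceil L\rceil$ and $g(t)=(2Lt)^{2h}$, and define
\[
G(p)=\sum_ic_iR_i(\langle v_i,p\rangle)-\sum_jD_j\bigl(14p_j^2+g(p_j)\bigr).
\]
By \eqref{eq:reward}, $G$ attains its maximum over $\R^{J'}$ at some point $p$.
As $G(p)\ge G(0)=0$,
\begin{equation}\label{eq:energy}
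\sum_jD_j\bigl(p_j^2+g(p_j)\bigr)\le M .
\end{equation}
Thus $\|p\|^2\le M/\tau_1$ and $g(p_j)\le n$. Since $n^{1/(2h)}<2$, we get
$\|p\|_\infty\le1/L$.

The Hessian of $G$ at $p$ is negative semidefinite, and
$g''\lesssim L^4(1+g)$. So, for an absolute constant $C$,
\begin{equation}\label{eq:hess}
X:=\sum_ic_i\phi_i''(y_i')v_iv_i^\top
\preceq CL^4\diag\bigl(D_j(1+g(p_j))\bigr).
\end{equation}
We test this inequality against $\Gamma=K+pp^\top$. The diagonal entries of
$\Gamma$ are at most $2$, and $\sum_jD_j\Gamma_{jj}\le3M$ by (a) and
\eqref{eq:energy}. Using \eqref{eq:energy} once more,
$\tr(X\Gamma)\lesssim L^4M$.

Call $i$ \emph{mobile} if $v_i^\top\Gamma v_i\ge1/16$, and write
\[
e_i=\frac{\varepsilon_i^2}{(y_i')^2+\varepsilon_i^2}
=\theta c_i\phi_i''(y_i').
\]
The sum of $e_i$ over mobile $i$ is at most
$16\theta\tr(X\Gamma)\lesssim L^4\theta M$.

If $i$ is not mobile, then $|\langle v_i,p\rangle|<1/4$ and
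$v_i^\top Kv_i<1/2$. For such $i\in I_1$, condition (d) gives
$|y_i'|+\varepsilon_i\ge1/4$, and hence
$e_i\le32\varepsilon_i^2\le32\theta c_i$. Let $E$ consist of $I_1$ together with
all mobile indices. We have shown that
\[
\sum_{i\in E}e_i\lesssim L^4\theta M .
\]
An index $i\notin E$ lies in $I_0$ and has $|y_i'|\ge1/4>\varepsilon_i$.
Therefore $N'\subseteq E$. Every $i\in N'$ has $e_i\ge1/2$, which gives the
bound on $|N'|$.

For $i\in E\setminus N'$, condition (b) gives $\|v_i\|^2/(y_i')^2\le2e_i$. For
$i\notin E$, we have $\|v_i\|^2/(y_i')^2\le16\|v_i\|^2$. Summing and using (c)
gives the bound on $\|V'\|_F^2$.

Finally, every $i\notin N'$ satisfies
\[
\frac1{(y_i')^2}\le\frac{2\phi_i''(y_i')}{\varepsilon_i}
\le\frac2\theta\,c_i\phi_i''(y_i'),
\]
so $V'^\top V'\preceq(2/\theta)X$. Delete the columns with $\lambda_j>\tau_1$ or
$D_jg(p_j)>\tau_1$. By (a) and \eqref{eq:energy}, there are at most
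$2M/\tau_1$ of them. The other columns have $D_j(1+g(p_j))\le4\tau_1$, so
\eqref{eq:hess} gives the operator norm bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
First reclassify as close every distant hyperplane whose row in $V$ has norm
greater than $1/L$. There are at most $L^2m$ of them, so now $|N|\le2L^2m$. The
bounds on $V$ are preserved.

Let $J^\circ$ consist of the columns in $J^*$ of squared norm at most $q\tau$.
Then $|J^\circ|\ge\nu-m/(q\tau)\ge\nu/2$. Form $J_1$ by including each element
of $J^\circ$ independently with probability $q$. Put
\[
\tau_1=20Lq\tau,\qquad M=C_1L^3m,
\]
where $C_1$ is a sufficiently large absolute constant. Note that
\begin{equation}\label{eq:ratio}
M/\tau_1\lesssim L^2m/(q\tau)\le L^2q^2\nu .
\end{equation}
In particular, $M\le n\tau_1$. Consider the three inequalities
\begin{equation}\label{eq:good}
|J_1|\ge q\nu/4,\qquad\|V_{J_1}\|^2\le\tau_1,\qquad\|V_{J_1}\|_F^2\le10qm .
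\end{equation}
The first fails with probability $o(1)$, because $q\nu\ge q^{-3}$. Applying
\eqref{eq:tropp} to the outer products of the sampled columns gives
$\E\|V_{J_1}\|^2\le2Lq\tau$. Also $\E\|V_{J_1}\|_F^2\le qm$. So the other two
inequalities each fail with probability at most $1/10$.

In both cases below we choose a set $J'\subseteq J_1$, as a function of $J_1$,
and obtain $w$ by rounding $J\setminus J'$. Every distant $i$ has
$\|a_{i,J}\|\le|\ell_i(z)|/L$. By Hoeffding's inequality, with probability at
least $1-2ke^{-L^2/8}=1-o(1)$,
\begin{equation}\label{eq:safe}
|\ell_i(w)|\ge|\ell_i(z)|/2\qquad\text{for every distant }i .
\end{equation}
Each case requires one further event, which fails with probability at most
$1/10$. By Lemma~\ref{lem:cost}(i), we can fix an outcome in which all these
events hold and $H(z)\le H(w)+1$.

We will apply Lemma~\ref{lem:push} with $v_i=a_{i,J'}/\sigma_i$ and
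$y_i=\ell_i(w)/\sigma_i$. The set $I_0$ will consist of distant hyperplanes,
with $\sigma_i=|\ell_i(z)|$. For $I_1$, the scales $\sigma_i$, the matrix $K$
and the numbers $\lambda_j$ will come from Lemma~\ref{lem:scale}. Once we know
that $\sum_{i\in I_1}c_i\le M$, conditions (a) and (c) follow from that lemma
and \eqref{eq:good}. Condition (d) for $I_0$ is \eqref{eq:safe}. It remains to
define the two sets and to check the total weight, condition (b), and condition
(d) for $I_1$.

\medskip\noindent\textbf{Case I:} $\theta=\sqrt q$. Take $J'=J_1$, write
$\rho_i=\|a_{i,J'}\|$, and ignore the hyperplanes with $\rho_i=0$. Let $I_0$
consist of the distant hyperplanes with $\rho_i\le\theta|\ell_i(z)|$, and let
$I_1$ consist of all the others, whether close or distant. For $i\in I_1$, set
\[
\eta_i=\rho_i+|\ell_i(w)|,\qquad
c_i=\max\Bigl\{1,\frac{\rho_i}{\theta\eta_i}\Bigr\}\in[1,1/\theta].
\]
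The further event is
\[
\sum_{i\text{ close}}\rho_i/\eta_i\lesssim L^3\theta m .
\]
With a suitable constant, it fails with probability at most $1/10$ by
Lemma~\ref{lem:sample} and Markov's inequality. On this event, the close
hyperplanes have total weight $\lesssim L^3m$.

For a distant $i\in I_1$, let $t_i=\rho_i/|\ell_i(z)|>\theta$. By
\eqref{eq:safe}, $c_i\le2t_i/\theta\le2t_i^2/q$. By \eqref{eq:good}, these
weights sum to at most $20m$. Hence $\sum_{i\in I_1}c_i\le M$ for large enough
$C_1$.

Condition (b) holds on $I_0$ by definition. On $I_1$ it holds because
$\|v_i\|\le\rho_i/\eta_i\le\varepsilon_i$. If $i\in I_1$ has
$v_i^\top Kv_i<1/2$, then $\sigma_i\le\sqrt2\,\eta_i$, so
\[
|y_i|+\varepsilon_i\ge\frac{|\ell_i(w)|}{\sqrt2\,\eta_i}+\frac{\rho_i}{\eta_i}
\ge\frac12 .
\]
This is condition (d).

\medskip\noindent\textbf{Case II:} $\theta=q$ and $\tau\le q^2$. We describe
$J'$ when \eqref{eq:good} holds, since the choice is irrelevant otherwise. Then
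$|J_1|\ge q^{-2}$.

For each close $i$, mark $q^{-2}$ coordinates in $J_1$ on which $|a_{ij}|$ is
largest. Let $\eta_i$ be the smallest of these $q^{-2}$ absolute values. Let
$J_2$ be the set of coordinates in $J_1$ that receive no mark. Then
\[
|J_1\setminus J_2|\le2L^2m/q^2\le2L^2q^3\nu,
\]
and $|a_{ij}|\le\eta_i$ for all close $i$ and all $j\in J_2$. Close hyperplanes
with $\eta_i=0$ vanish on $J_2$ and can be ignored.

Define $\Psi$ as in Lemma~\ref{lem:scale}, using the remaining close hyperplanes
with $c_i=1$. Their total weight is at most $M$. Choose $J'\subseteq J_2$ to
minimize
\[
\Psi(J')+\tau_1|J_2\setminus J'| .
\]
Comparing $J'$ with $J'\setminus\{j\}$ shows that $\lambda_j\le\tau_1$ for every
$j\in J'$. Next compare $J'$ with $J_2$. Every feasible $K$ satisfies
$a_{i,J_2}^\top Ka_{i,J_2}\le n^2\eta_i^2$, so
\[
\tau_1|J_2\setminus J'|\le\Psi(J_2)-\Psi(J')
\le\Psi(J_2)-\Psi(\emptyset)\le M\log(1+n^2).
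\]
Together with \eqref{eq:ratio}, this gives $|J'|\ge q\nu/5$.

All marked coordinates are rounded. Corollary~\ref{cor:blocks}, with these
coordinates as singleton blocks, shows that $P(|\ell_i(w)|\le\eta_i)\le14q$ for
each remaining close $i$. The further event is that at most $280L^2qm$ of these
inequalities hold. By Markov's inequality, it fails with probability at most
$1/10$.

Set aside the hyperplanes with $|\ell_i(w)|\le\eta_i$. Let $I_1$ consist of the
other remaining close hyperplanes, and let $I_0$ consist of all distant ones. We
keep the same $K$, $\sigma_i$ and $\lambda_j$. Omitting hyperplanes preserves
(a) and (c).

By (a), every $i$ has $\|v_i\|^2\le3\tau_1\le60Lq^3\le q^2$, which is (b). If
$i\in I_1$ has $v_i^\top Kv_i<1/2$, then
$|y_i|\ge\eta_i/\sigma_i\ge1/\sqrt2$, which is (d).

\medskip
In either case, take $p$ from Lemma~\ref{lem:push} and put $z'=w+p$. The free
set is $J'$. The close set is $N'$, together with any hyperplanes that were set
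aside. Since $\ell_i(z')=\sigma_iy_i'$, the matrix of the new position is $V'$,
apart from zero rows.

The number of close hyperplanes and $\|V'\|_F^2$ are both
$\lesssim L^7\theta m$, and hence at most $\Lambda\theta m$. By
\eqref{eq:ratio}, at least $q\nu/5-2M/\tau_1\ge q\nu/8$ columns remain after the
deletion in Lemma~\ref{lem:push}. Their squared operator norm is
$\lesssim L^5q\tau/\theta$, and hence at most $\Lambda q\tau/\theta$. So the new
position has the stated parameters.

For $j\in J'$, we have $|z_j'-z_j|=|p_j|\le1/L$. Finally,
$2\|p\|^2\le2M/\tau_1\le m/(q^2\tau)$ by \eqref{eq:ratio}, and
Lemma~\ref{lem:cost}(ii) gives
\[
H(z)\le H(w)+1\le2H(z')+1+\frac{m}{q^2\tau}.\qedhere
\]
\end{proof}

\end{document}
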